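\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bftheta}{\boldsymbol{\theta}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Sharp restriction estimates for diagonal forms of low degree}
\author{Claude}
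\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at every exponent $p \geq 2$, the power of $N$ in the discrete
restriction estimate for the Fermat hypersurface
\begin{align*}
 \{\, \bfn \in \Z^d \cap [-N,N]^d \,:\, n_1^k + \dotsb + n_d^k = 0 \,\},
\end{align*}
when $k = 3$ and $d \geq 20$, and when $k = 5$ and $d$ is large.
We do the same for the graphs of these forms, in every dimension $d \geq 2$
in the cubic case, and we prove analogues for quartic forms with balanced signs.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $R(\bfn) = c_1 n_1^k + \dotsb + c_d n_d^k$ be a diagonal form of degree
$k \geq 3$ with non-zero integer coefficients.
We study the restriction problem for its level sets and for its graph,
\begin{align*}
 Z_m = \{\, \bfn \in \Z^d \cap [-N,N]^d : R(\bfn) = m \,\},
 \qquad
 \Gamma = \{\, (R(\bfn),\bfn) : \bfn \in \Z^d \cap [-N,N]^d \,\}.
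\end{align*}
For $a : \Z^d \rightarrow \C$ supported on $[-N,N]^d$, write
\begin{align*}
 F_a(\alpha,\bftheta) &= \sum_{\bfn} a(\bfn) e( \alpha R(\bfn) + \bftheta \cdot \bfn )
 &&(\alpha \in \T,\ \bftheta \in \T^d).
\end{align*}
The problem for $\Gamma$ is to find the largest possible size of $\|F_a\|_p / \|a\|_2$.
The problem for $Z_m$ is the same with $a$ supported on $Z_m$, in which case
$\|F_a\|_p$ is the norm of $\sum a(\bfn) e(\bftheta \cdot \bfn)$ in $L^p(\T^d)$.

For quadratic forms these questions go back to
Bourgain~\cite{Bourgain:Sphere,Bourgain:Lattice}. Bourgain and
Demeter~\cite{BD:Decoupl,BD:Hypersurf} answered the one on graphs in every
signature, up to a factor $N^\eps$. Much less is known in higher degree.
For level sets, Cook, Hughes and Palsson~\cite{CHP} obtained estimates for large $p$
by the circle method and the Tomas--Stein argument.
For the curve $(n^3,n)$, Bourgain~\cite{Bourgain:Lattice} treated $p \leq 6$ and
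Hughes and Wooley~\cite{HW} treated $p \geq 10$; see also~\cite{LW}.
For the graphs of $n_1^k + \dotsb + n_d^k$, called $k$-paraboloids,
one has the following.

\begin{theorem}[Henriot--Hughes~\cite{HH:Parab}, special case]
\label{thm:HH}
Let $k \in \{3,4,5\}$ and $R(\bfn) = n_1^k + \dotsb + n_d^k$. Then
$\|F_a\|_p^p \lesssim N^{\frac{dp}{2} - (d+k)} \|a\|_2^p$ for $p > 2 + \frac{k2^k}{d}$.
\end{theorem}

The range proposed in~\cite{HH:Parab} is $p > 2 + \frac{2k}{d}$.
For odd $k$ and $d \geq 2$ it has to be corrected, because the form vanishes on a
rational subspace of dimension
\begin{align*}
 s = \lfloor d/2 \rfloor.
\end{align*}
Our main results show that no further correction is needed, for level sets
or for graphs, in the following degrees and dimensions.

\begin{theorem}
\label{thm:Hyper}
Suppose that $k = 3$ and $d \geq 20$, or $k = 4$ and $d \geq 208$, or $k = 5$ and
$d \geq 2400$. For every $m \in \Z$ and every $a$ supported on $Z_m$,
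\begin{align*}
 \|F_a\|_p^p \lesssim
 \begin{cases}
  N^{\frac{sp}{2} - s + \eps} \|a\|_2^p & \text{if $2 \leq p \leq 2 + \frac{2k}{d-k-s}$,} \\
  N^{\frac{(d-k)p}{2} - d} \|a\|_2^p & \text{if $p > 2 + \frac{2k}{d-k-s}$.}
 \end{cases}
\end{align*}
\end{theorem}

\begin{theorem}
\label{thm:Graph}
Suppose that $k = 3$ and $d \geq 2$, or $k = 4$ and $d \notin \{1,3,5\}$, or $k = 5$ and
$d \geq 2400$. For every $a$ supported on $[-N,N]^d$,
\begin{align*}
 \|F_a\|_p^p \lesssim
 \begin{cases}
  N^{\frac{sp}{2} - s + \eps} \|a\|_2^p & \text{if $2 \leq p \leq 2 + \frac{2k}{d-s}$,} \\
  N^{\frac{dp}{2} - (d+k)} \|a\|_2^p & \text{if $p > 2 + \frac{2k}{d-s}$.}
 \end{cases}
\end{align*}
\end{theorem}

The constants do not depend on $m$ or on the $c_i$.
Apart from the factors $N^\eps$, all four bounds are attained when
$R = n_1^k - n_2^k + n_3^k - \dotsb \pm n_d^k$ and $m = 0$
(see Appendix~\ref{sec:lower}). For odd $k$ this is the Fermat form, up to
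changes of sign of the variables. In particular the critical exponent of the cubic
paraboloid is $2 + 6/\lceil d/2 \rceil$ for all $d \geq 2$, whereas
Theorem~\ref{thm:HH} requires $p > 2 + 24/d$.

For cubic forms, the exponent $2 + 6/d$ predicted by the circle method
reappears when the small values of $F_a$ are discarded.

\begin{theorem}
\label{thm:Trunc}
Let $k \geq 3$, $d \geq 1$ and $p = 2 + \frac{6}{d}$.
For every $a$ supported on $[-N,N]^d$,
\begin{align*}
 \int_{|F_a| \geq N^{d/4 + \eps} \|a\|_2} |F_a|^p \lesssim_\eps N^\eps \|a\|_2^p.
\end{align*}
\end{theorem}

The exponent $d/4$ cannot be lowered when $d$ is even.
For $k = 3$, the truncated estimates of~\cite{HH:Parab} start at the height
$N^{3d/8 + \eps}$, and cover all $p > 2 + 6/d$ only when $d < 12$.
The height $N^{d/4}$ was reached for quadratic forms in~\cite{HH:Quad}.

Combined with Weyl's inequality, the Tomas--Stein argument controls only the values
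of $|F_a|$ above $N^{d/2 - d2^{-k}} \|a\|_2$, and we use it only there.
To go lower, we factor $a(\bfn)$ as a product of matrices $T_1(n_1) \cdots T_d(n_d)$,
so that $F_a$ becomes a product of $d$ one-dimensional exponential sums with matrix
coefficients. We then estimate the large singular values of these sums, uniformly in
the size of the matrices. This is done by a matrix version of Hua's lemma, and by a
sixth moment bound in the spirit of Harcharras's non-commutative
$\Lambda(p)$ sets~\cite{Harcharras}. Unlike a scalar sum, a matrix sum has two
square functions, and their imbalance produces exactly the loss
$N^{sp/2 - s}$.

We have not optimized the lower bounds on $d$. We do not settle the case $d = 1$ or the
degrees $k \geq 6$, and we make no claim of sharpness for forms that vanish on no
rational subspace of dimension $s$, such as $n_1^4 + \dotsb + n_d^4$.

\section{Notation}
\label{sec:notat}

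We write $e(x) = e^{2\pi i x}$ and $I = \{0,1,\dots,N\}$, and we assume as we may that
$N$ is a large integer. Implied constants may depend on $d$, $k$, the Lebesgue exponents
and small parameters such as $\eps$, but never on the sizes of matrices.
We write $A \lessapprox B$ when $A \lesssim_\eps N^\eps B$ for every $\eps > 0$.

For a matrix $X$, we denote by $\|X\|$ and $\|X\|_\HS$ its operator and Hilbert--Schmidt
norms, and we let $|X| = (X^*X)^{1/2}$ and $\re X = \frac12(X + X^*)$.
Hermitian matrices are ordered as quadratic forms, with scalars standing for multiples
of the identity. Expressions such as $1_{X > M}$ denote spectral projections.
For a matrix function $W$ on a torus we let $\|W\|_2^2 = \int \|W\|_\HS^2$.
We often use the Cauchy--Schwarz inequality in the form
\begin{align}
\label{eq:CS}
 \Big| \sum_j A_j B_j \Big|^2 \leq \Big\| \sum_j A_j A_j^* \Big\| \sum_j B_j^* B_j.
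\end{align}
If $G \geq 0$ and $G = G_1 + G_2$ with $\|G_1\| \leq M/2$, then
$\|G_1 1_{G > M}\|_\HS \leq \frac12 \|G 1_{G>M}\|_\HS$, and so
\begin{align}
\label{eq:Tail}
 \| G 1_{G > M} \|_\HS \leq 2 \|G_2\|_\HS.
\end{align}

\section{Matrix products}
\label{sec:prod}

We start from the matrix product, or tensor train, decomposition of
Vidal~\cite{Vidal} and Oseledets~\cite{Oseledets}.
We give the proof since the normalization matters to us.

\begin{lemma}
\label{thm:prod:Vidal}
Let $a : I^d \rightarrow \C$ with $\|a\|_2 = 1$. There are positive definite diagonal
matrices $D_0,\dots,D_d$ of size at most $|I|^d$, with $D_0 = D_d = (1)$ and
$\tr D_i^2 = 1$, and matrices $A_i(n)$ such that $a(\bfn) = A_1(n_1) \cdots A_d(n_d)$ and
\begin{align}
\label{eq:prod:Vidal}
 \sum_n A_i(n)^* D_{i-1} A_i(n) = D_i,
 \qquad
 \sum_n A_i(n) D_i A_i(n)^* = D_{i-1}.
\end{align}
\end{lemma}

\begin{proof}
For each $i$, the singular value decomposition gives
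\begin{align*}
 a(\bfn) = v_i(n_1,\dots,n_i) \, D_i \, w_i(n_{i+1},\dots,n_d),
\end{align*}
with row vectors $v_i$ and column vectors $w_i$ such that $\sum v_i^* v_i$ and
$\sum w_i w_i^*$ are the identity. We take $v_0 = w_d = 1$ and $w_0 = v_d = a$.
Fix $n_i$. As a function of the earlier variables, $a$ lies in the span of the
coordinates of $v_{i-1}$, and as a function of the later ones it lies in the span of
those of $w_i$. Hence $a(\bfn) = v_{i-1} C_i(n_i) w_i$ for some matrix $C_i(n_i)$.
By orthonormality,
\begin{align*}
 v_{i-1} C_i(n_i) = v_i D_i, \qquad C_i(n_i) w_i = D_{i-1} w_{i-1}.
\end{align*}
It follows that $\sum_n C_i(n)^* C_i(n) = D_i^2$, that $\sum_n C_i(n) C_i(n)^* = D_{i-1}^2$,
and that $a = v_d = C_1 D_1^{-1} C_2 \cdots D_{d-1}^{-1} C_d$.
We take $A_i = D_{i-1}^{-1/2} C_i D_i^{-1/2}$.
\end{proof}

We call a scalar sequence $T_1(n_1) \cdots T_d(n_d)$ on $I^d$ a \emph{regular product} if
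there are positive numbers $\delta_0,\dots,\delta_d$ with $\delta_0 = \delta_d = 1$ such that,
writing $b_i = \delta_i / \delta_{i-1}$,
\begin{align}
\label{eq:prod:Regular}
 \sum_n T_i(n)^* T_i(n) \leq b_i,
 \quad
 \sum_n T_i(n) T_i(n)^* \leq \frac{1}{b_i},
 \quad
 \sum_n \|T_i(n)\|_\HS^2 \leq \frac{4}{\delta_{i-1} \delta_i}.
\end{align}
For such a sequence $a$ we have
\begin{align}
\label{eq:prod:Split}
 F_a(\alpha,\bftheta) = U_1(c_1\alpha,\theta_1) \cdots U_d(c_d\alpha,\theta_d),
 \qquad
 U_i(\alpha,\theta) = \sum_{n \in I} T_i(n) e(\alpha n^k + \theta n).
\end{align}
To integrate products of this type, we associate to a matrix function $W$ on $\T$ the numbers
\begin{align*}
 \col(W) = \Big\| \int_\T W^* W \dd\theta \Big\|,
 \qquad
 \row(W) = \Big\| \int_\T W W^* \dd\theta \Big\|.
\end{align*}
For functions of $(\alpha,\theta)$ they are taken at fixed $\alpha$.
Thus $\col(U_i) \leq b_i$ and $\row(U_i) \leq 1/b_i$.

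\begin{lemma}
\label{thm:prod:Chain}
Suppose that the product $W(\bftheta) = W_1(\theta_1) \cdots W_d(\theta_d)$ is a scalar.
Then, for each $i$,
\begin{align}
\label{eq:prod:ChainOne}
 \|W\|_2^2 &\leq \|W_i\|_2^2 \prod_{j < i} \col(W_j) \prod_{j > i} \row(W_j),
 \\
\label{eq:prod:ChainAll}
 \|W\|_2^4 &\leq \prod_{j=1}^d \col(W_j) \row(W_j).
\end{align}
\end{lemma}

\begin{proof}
Write $W = v W_i w$. Integrating in $\theta_1, \theta_2, \dots$ successively gives
$\int v^* v \leq \prod_{j<i} \col(W_j)$, and similarly
$\int w w^* \leq \prod_{j > i} \row(W_j)$.
Since $|W|^2 = \tr( W_i^* v^* v W_i w w^* )$, we get~\eqref{eq:prod:ChainOne}.
As $\|W_1\|_2^2 = \row(W_1)$ and $\|W_d\|_2^2 = \col(W_d)$, the product of the cases
$i = 1$ and $i = d$ is~\eqref{eq:prod:ChainAll}.
\end{proof}

\begin{proposition}
\label{thm:prod:Dcp}
Let $a : I^d \rightarrow \C$ with $\|a\|_2 = 1$. Then $2^{-d/2} a$ is the sum of
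$O((\log N)^d)$ regular products and of a sequence of $\ell^1$ norm $O(1)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{thm:prod:Vidal}. For $\delta_i \in \{1,\frac12,\frac14,\dots\}$, consider
the indices at which the diagonal entry of $D_i$ lies in $(\delta_i/2,\delta_i]$.
There are at most $\min(4\delta_i^{-2},|I|^d)$ of them.
Let $\sqrt2\, T_i(n)$ be the submatrix of $A_i(n)$ with the rows attached to $\delta_{i-1}$
and the columns attached to $\delta_i$.
Block multiplication writes $2^{-d/2} a$ as the sum over all tuples $\delta$ of the products
$a_\delta = T_1 \cdots T_d$. The first two bounds in~\eqref{eq:prod:Regular} follow
from~\eqref{eq:prod:Vidal}, and the third follows by taking the trace of the first.

That trace is also at most $|I|^d b_i$, so that
$\|a_\delta\|_2^2 \leq |I|^d \delta_i^2$ for each $i$, by~\eqref{eq:prod:ChainOne}
and Plancherel. Thus $\|a_\delta\|_1 \leq |I|^d \min_i \delta_i$.
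At most $(j+1)^d$ tuples have $\min_i \delta_i = 2^{-j}$, so those with
$\min_i \delta_i < N^{-2d}$ contribute $O(1)$ in $\ell^1$.
\end{proof}

\section{Matrix restriction estimates}
\label{sec:mat}

In this section we fix $b > 0$ and rectangular matrices $T_n$, vanishing for
$n \notin I$, such that
\begin{align*}
 C := \sum_n T_n^* T_n \leq b, \qquad C' := \sum_n T_n T_n^* \leq 1/b.
\end{align*}
We let $\beta = \max(b,1/b)$ and $\mu = \sum_n \|T_n\|_\HS^2$, and we define
\begin{align*}
 U(\alpha,\theta) = \sum_n T_n e(\alpha n^k + \theta n),
 \qquad
 U^{>\Lambda} = U 1_{U^*U > \Lambda},
 \qquad
 U^{\leq \Lambda} = U - U^{>\Lambda}.
\end{align*}
Discarding singular values decreases both $U^*U$ and $UU^*$, so
$\col(U^{\leq\Lambda}) \leq b$ and $\row(U^{\leq \Lambda}) \leq 1/b$.
Transposing the $T_n$ replaces $b$ by $1/b$, exchanges $\col$ and $\row$, and preserves
singular values. By~\eqref{eq:CS}, we have the trivial bound
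\begin{align}
\label{eq:mat:Trivial}
 \|U(\alpha,\theta)\|^2 \leq 2N/\beta.
\end{align}

Our first estimate comes from the sixth moment.
As in~\cite{Harcharras}, one has to count representations by alternating sums.

\begin{proposition}
\label{thm:mat:Six}
For $\Lambda \geq 4\beta$, we have $\|U^{>\Lambda}\|_2^2 \lessapprox \Lambda^{-2} \mu$.
\end{proposition}

\begin{proof}
We first show that for $u,u' \in \Z$ the system
\begin{align*}
 n_1 - n_2 + n_3 = u, \qquad n_1^k - n_2^k + n_3^k = u', \qquad n_2 \notin \{n_1,n_3\}
\end{align*}
has $\lessapprox 1$ solutions in $I^3$. At most one has $n_1 = n_3 = 0$.
For the others, $x = \frac12(n_1 + n_3)$ is positive, so $g(y) = (x+y)^k + (x-y)^k$ is a
strictly increasing function of $|y|$. Therefore
$u^k - u' = g(x - n_2) - g(x - n_1)$ is non-zero. This integer is $O(N^k)$ and is divisible by
$n_1 - n_2$ and by $n_3 - n_2$. These two differences and $u$ determine the solution, so
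the claim follows from the divisor bound.

Now write $UU^*U = C'U + UC + W$. The sum $W$ consists of the terms
$T_{n_1} T_{n_2}^* T_{n_3}$ with $n_2 \notin \{n_1,n_3\}$, minus those with
$n_1 = n_2 = n_3$. By Plancherel and Cauchy--Schwarz,
\begin{align*}
 \|W\|_2^2 \lessapprox \sum_{n_1,n_2,n_3} \|T_{n_1} T_{n_2}^* T_{n_3}\|_\HS^2
 = \sum_n \tr( T_n C T_n^* C' ) \leq \mu.
\end{align*}
Multiply the identity for $UU^*U$ by $1_{UU^* > \Lambda}$ on the left and by
$1_{U^*U > \Lambda}$ on the right. This gives, pointwise,
$\Lambda \|U^{>\Lambda}\|_\HS \leq 2\beta \|U^{>\Lambda}\|_\HS + \|W\|_\HS$,
and the proposition follows.
\end{proof}

We next adapt Hua's lemma~\cite[Lemma~2.5]{Vaughan} to matrices.
Let $\mathcal{H} = \{ h \in \Z : 0 < |h| \leq N \}$. For $\bfh \in \mathcal{H}^j$, let
$\phi_\bfh(n)$ be the polynomial obtained from $n^k$ by taking forward differences with
steps $h_1,\dots,h_j$. For $j \leq k$ it has degree $k - j$, and its values are
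divisible by each $h_i$.
A \emph{system of order $j$ and size $J$} is a family of matrices $B_{\bfh,n}$,
$\bfh \in \mathcal{H}^j$, vanishing for $n \notin I$, together with orthogonal projections
$Q_\bfh$ such that
\begin{align}
\label{eq:mat:System}
 B_{\bfh,n} = B_{\bfh,n} Q_\bfh,
 \quad
 \sum_\bfh Q_\bfh \leq 2J,
 \quad
 \sum_n B_{\bfh,n} B_{\bfh,n}^* \leq \frac1J,
 \quad
 V_0 := \sum_{\bfh,n} B_{\bfh,n}^* B_{\bfh,n} \leq 1.
\end{align}
Its mass is $\nu = \tr V_0$, and its square function is
\begin{align*}
 V(\alpha) = \sum_\bfh \Big| \sum_n B_{\bfh,n} e( \alpha \phi_\bfh(n) ) \Big|^2.
\end{align*}

\begin{lemma}
\label{thm:mat:Hua}
Let $\Psi_0(M) = M^{-2}$, $\Psi_1(M) = N M^{-4}$ and $\Psi_2(M) = N^4 M^{-8}$.
If $i \in \{0,1,2\}$ and $i + j \leq k - 2$, then every system of order $j$, size $J$ and
mass $\nu$ satisfies
\begin{align*}
 \int_\T \tr 1_{V > M} \dd\alpha \lessapprox \frac{\nu}{J} \Psi_i(M)
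 \qquad (M \geq 2k).
\end{align*}
\end{lemma}

\begin{proof}
For $h \in \mathcal{H}$ let $Y_{\bfh,h,n} = B_{\bfh,n}^* B_{\bfh,n+h}$, so that
\begin{align}
\label{eq:mat:Diff}
 V(\alpha) = V_0 + \sum_{\bfh,h,n} Y_{\bfh,h,n} \, e( \alpha \phi_{\bfh,h}(n) ).
\end{align}
The third condition in~\eqref{eq:mat:System} gives
\begin{align}
\label{eq:mat:YBounds}
 \sum_{\bfh,h,n} Y_{\bfh,h,n} Y_{\bfh,h,n}^* \leq \frac{V_0}{J},
 \qquad
 \sum_{\bfh,h,n} Y_{\bfh,h,n}^* Y_{\bfh,h,n} \leq \frac{V_0}{J}.
\end{align}

Suppose first that $i = 0$. Since $\phi_\bfh$ takes each value at most $k$ times,
orthogonality and~\eqref{eq:CS} show that the mean $\overline{V} = \int V$ is at most
$kV_0 \leq k$. As in~\cite{HW}, the equation $\phi_{\bfh,h}(n) = u$ has
$\lessapprox 1$ solutions when $u \neq 0$: all the steps divide $u$, and $\phi_{\bfh,h}$ is
non-constant. Hence $\|V - \overline{V}\|_2^2 \lessapprox \nu/J$ by Plancherel
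and~\eqref{eq:mat:YBounds}, and we conclude by~\eqref{eq:Tail}.

For $i \geq 1$ we argue by induction. We may assume that $M^2 \geq 48kN$, since otherwise
$\Psi_0(M) \lesssim \Psi_i(M)$. Let $J' = 2NJ$ and
\begin{align*}
 \Omega_{\bfh,h} = J' \sum_n Y_{\bfh,h,n} Y_{\bfh,h,n}^* + \frac{Q_\bfh}{J},
 \qquad
 B'_{\bfh,h,n} = \Omega_{\bfh,h}^{-1/2} \, Y_{\bfh,h,n}.
\end{align*}
The inverse is taken on the range of $Q_\bfh$, which is legitimate because
$Y_{\bfh,h,n} = Q_\bfh Y_{\bfh,h,n} Q_\bfh$.
We have $\sum_n B'_{\bfh,h,n} (B'_{\bfh,h,n})^* \leq 1/J'$ by construction.
Also $\Omega_{\bfh,h}^{-1} \leq J$, so that $\sum (B')^* B' \leq V_0$
by~\eqref{eq:mat:YBounds}. With the projections $Q_{\bfh,h} = Q_\bfh$, the family $B'$ is
therefore a system of order $j+1$, size $J'$ and mass at most $\nu$.
Let $V'$ be its square function.
Since $\sum_{\bfh,h} \Omega_{\bfh,h} \leq 3J'/J = 6N$, it follows from~\eqref{eq:mat:Diff}
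and~\eqref{eq:CS} that
\begin{align*}
 (V - V_0)^2 \leq 6N V'.
\end{align*}
A unit vector $v$ in the range of $1_{V > M}$ has $\|(V - V_0)v\| > M/2$, and so
$\langle V'v,v \rangle > M^2/(24N)$. By the min-max principle,
$\tr 1_{V > M} \leq \tr 1_{V' > M^2/(24N)}$. The induction closes because
$\Psi_i(M) = N^{-1} \Psi_{i-1}(M^2/N)$.
\end{proof}

The previous lemma applies to $U^*U$ after a spectral decomposition.

\begin{lemma}
\label{thm:mat:Square}
We can write $U^*U = C + \re \sum_{j=1}^L X_j$ with $L \lesssim (\log N)^2$, so that the
following holds. For each $j$ there is a number $1 \leq H_j \leq 2N$ such that
$V_j(\alpha) = \int_\T X_j^* X_j \dd\theta$ satisfies
\begin{gather}
\label{eq:mat:XBounds}
 X_j(\alpha,\theta)^* X_j(\alpha,\theta) \leq 2 H_j V_j(\alpha),
 \qquad V_j(\alpha) \leq 2 b^2 H_j,
 \\
\label{eq:mat:VTail}
 \int_\T \tr 1_{V_j > M} \dd\alpha \lessapprox \frac{\mu}{b H_j} \Psi_i(M)
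 \qquad (M \geq 2k,\ 0 \leq i \leq \min(2,k-3)).
\end{gather}
\end{lemma}

\begin{proof}
We have $U^*U = C + \sum_{h \in \mathcal{H}} G_h(\alpha) e(h\theta)$, where
$G_h(\alpha) = \sum_n T_n^* T_{n+h} e(\alpha \phi_h(n))$.
Note that $G_h^* = G_{-h}$, and that $\|G_h\| \leq b$ by~\eqref{eq:CS}. Let
\begin{align*}
 \rho_h = \sum_n T_n^* T_{n+h} T_{n+h}^* T_n,
 \qquad\text{so that}\qquad
 \sum_{h} \rho_h \leq \sum_n T_n^* C' T_n \leq \frac{C}{b} \leq 1.
\end{align*}
Let $H$ run over the powers of two from $1$ to $H_0$, where $N \leq H_0 < 2N$.
Let $E_{h,H}$ be the spectral projection of $\rho_h$ on $(\frac{1}{2H},\frac1H]$ if
$H < H_0$, and on $[0,\frac{1}{H_0}]$ if $H = H_0$.
Then $\sum_H E_{h,H} = 1$. Moreover $\sum_h E_{h,H} \leq 2H$, because
$E_{h,H} \leq 2H\rho_h$ in the first case and $|\mathcal{H}| \leq 2H_0$ in the second. Define
\begin{align*}
 X_{H,H'} = \sum_{h \in \mathcal{H}} E_{h,H} \, G_h(\alpha) \, E_{-h,H'} \, e(h\theta).
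\end{align*}
These functions sum to $U^*U - C$, and $X_{H,H'}^* = X_{H',H}$.
We let the $X_j$ be the $X_{H,H'}$ with $H' \leq H$, listed twice when $H' < H$, and we set
$H_j = H$.

The first bound in~\eqref{eq:mat:XBounds} follows from~\eqref{eq:CS} and
$\sum_h E_{h,H} \leq 2H$. The second follows from $\|G_h\| \leq b$ and
$\sum_h E_{-h,H'} \leq 2H$. Finally, $V_j$ is the square function of
\begin{align*}
 B_{h,n} = E_{h,H} T_n^* T_{n+h} E_{-h,H'}, \qquad Q_h = E_{-h,H'}.
\end{align*}
We have $\sum_n B_{h,n} B_{h,n}^* \leq \rho_h E_{h,H} \leq 1/H$ and
$\sum_n B_{h,n}^* B_{h,n} \leq \rho_{-h} E_{-h,H'} \leq \rho_{-h}$.
This is thus a system of order $1$, size $H$ and mass at most $\mu/b$, and
Lemma~\ref{thm:mat:Hua} gives~\eqref{eq:mat:VTail}.
\end{proof}

We can now improve on Proposition~\ref{thm:mat:Six} when $\Lambda$ exceeds $N^{1/2}$.

\begin{proposition}
\label{thm:mat:Eight}
Let $\eps > 0$ and $\Lambda \geq N^{1/2 + \eps}$. Then
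$\|U^{>\Lambda}\|_2^2 \lessapprox \Lambda^{-3} \mu$.
If $k \geq 4$, we also have $\|U^{>\Lambda}\|_2^2 \lessapprox N^3 \Lambda^{-7} \mu$.
\end{proposition}

\begin{proof}
By transposition and~\eqref{eq:mat:Trivial}, we may assume that
$1 \leq b \leq 2N^{1/2} \leq \Lambda/4$.
Apply Lemma~\ref{thm:mat:Square}, and let $M_j = \Lambda^2/(32 L^2 H_j)$ and
$P_j = 1_{V_j > M_j}$. For large $N$ we have $M_j \geq 2k$.
By~\eqref{eq:mat:XBounds}, $\|X_j(1 - P_j)\| \leq \Lambda/(4L)$, so $U^*U$ differs from
$\re \sum_j X_j P_j$ by at most $\Lambda/2$ in operator norm. By~\eqref{eq:Tail},
\begin{align*}
 \Lambda \|U^{>\Lambda}\|_2^2
 \leq \| U^*U 1_{U^*U > \Lambda} \|_2^2
 \lessapprox \max_j \|X_j P_j\|_2^2
 = \max_j \int_\T \tr( V_j P_j ) \dd\alpha.
\end{align*}
Summing~\eqref{eq:mat:VTail} over dyadic multiples of $M_j$, the last integral is
$\lessapprox \mu M_j \Psi_i(M_j)/H_j$. This is $\lessapprox \mu \Lambda^{-2}$ for $i = 0$, and
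$\lessapprox \mu N H_j^2 \Lambda^{-6} \lesssim \mu N^3 \Lambda^{-6}$ for $i = 1$.
\end{proof}

For quintic forms we need a decomposition whose savings multiply over the $d$ factors.

\begin{proposition}
\label{thm:mat:Layers}
Let $k \geq 5$ and $N^{1/2} \leq M \leq N$. There is a function
$\wt{U} = \sum_\Lambda U_\Lambda$, the sum having $O(\log N)$ terms, such that
$\|U - \wt{U}\|_2^2 \lessapprox N^4 M^{-9} \mu$ and, everywhere,
\begin{align*}
 \col(\wt{U}) \leq b, \quad \row(\wt{U}) \leq \frac1b, \quad
 \|U_\Lambda\|^2 \leq 2\Lambda, \quad
 \col(U_\Lambda) \row(U_\Lambda) \lessapprox \frac{M}{\Lambda}.
\end{align*}
\end{proposition}

\begin{proof}
We may assume that $b \geq 1$. If $b > M$, we take $\wt{U} = U_M = U$ and
use~\eqref{eq:mat:Trivial}. Suppose then that $b \leq M$.
Let $P(\alpha)$ be the orthogonal projection on the sum of the ranges of the
$1_{V_j(\alpha) > bM}$, and let $\wt{U} = U(1 - P)$.
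Since $P$ does not depend on $\theta$, the bounds on $\col(\wt{U})$ and $\row(\wt{U})$ hold.
By~\eqref{eq:mat:XBounds}, only the indices with $bH_j > M/2$ contribute to $P$.
Thus~\eqref{eq:mat:VTail} gives
\begin{align*}
 \|U - \wt{U}\|_2^2 \leq b \int_\T \tr P \dd\alpha
 \lessapprox b \cdot \frac{\mu}{M} \cdot N^4 (bM)^{-8} \leq N^4 M^{-9} \mu.
\end{align*}

Let $X = \sum_j X_j (1 - P)$. Then $\col(X) \leq L^2 bM$, $\|X\| \leq N^{O(1)}$ and, for all
vectors $v$,
\begin{align}
\label{eq:mat:Dom}
 \|\wt{U} v\|^2 \leq b \|v\|^2 + \|v\| \|Xv\|.
\end{align}
Let $\Pi_M = 1_{|X| \leq M}$, let $\Pi_\Lambda = 1_{\Lambda/2 < |X| \leq \Lambda}$ for
$\Lambda = 2M, 4M, \dots$, and set $U_\Lambda = \wt{U} \Pi_\Lambda$.
Clearly $\row(U_\Lambda) \leq 1/b$, and~\eqref{eq:mat:Dom} gives
$U_\Lambda^* U_\Lambda \leq 2\Lambda \Pi_\Lambda$.
For $\Lambda > M$ the right-hand side is at most $8 X^*X/\Lambda$, so that
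$\col(U_\Lambda) \lessapprox bM/\Lambda$.
Since $U_M = \wt{U} - \sum_{\Lambda > M} U_\Lambda$, we also have $\col(U_M) \lessapprox b$.
\end{proof}

\section{Proof of Theorems~\ref{thm:Hyper}, \ref{thm:Graph} and~\ref{thm:Trunc}}
\label{sec:proof}

From now on $a$ is supported on $[-N,N]^d$ and $\|a\|_2 = 1$.
We let $E_\lambda = \{ |F_a| \geq \lambda \}$, and we begin by combining the two previous
sections.

\begin{proposition}
\label{thm:proof:Mass}
Let $\eps > 0$, $s \leq \ell \leq d$ and $\lambda = N^{\ell/2 + \eps}$.
Uniformly in $\ell$, we have $\int_{E_\lambda} |F_a|^2 \lessapprox N^{-z}$ in each of the
following cases:
\begin{enumerate}
\item[(i)] $d$ is odd, $\ell \leq d/2$ and $z = 2(\ell - s)$;
\item[(ii)] $\ell \geq d/2$ and $z = 3\ell/d$;
\item[(iii)] $k \geq 4$, $\ell \geq d/2$ and $z = 7\ell/d - 3$;
\item[(iv)] $k \geq 5$, $\ell \geq d/2$ and $z = 9(\ell - 10)/d - 4$.
\end{enumerate}
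\end{proposition}

\begin{proof}
It suffices to find, for every $\eps' > 0$, a decomposition
\begin{align}
\label{eq:proof:Dcp}
 F_a = F' + F'', \qquad \|F'\|_\infty^2 \lesssim N^{\ell + \eps'}, \qquad
 \|F''\|_2^2 \lessapprox N^{-z},
\end{align}
since then $|F_a| \leq 2|F''|$ on $E_\lambda$ when $\eps' \leq \eps$.
Splitting $a$ into orthants and changing signs, we may assume that $a$ is supported on $I^d$.
By Proposition~\ref{thm:prod:Dcp}, it is enough to obtain~\eqref{eq:proof:Dcp} for a regular
product. We use the notation~\eqref{eq:prod:Regular} and~\eqref{eq:prod:Split}, and we write
$\beta_i$, $\mu_i$ for the parameters of $U_i$ in Section~\ref{sec:mat}.

Suppose that we have functions $\wt{U}_i$ with
\begin{align}
\label{eq:proof:Approx}
 \col(\wt{U}_i) \leq b_i, \qquad \|U_i - \wt{U}_i\|_2^2 \lessapprox N^{-z} \mu_i,
\end{align}
and let $\wt{F} = \wt{U}_1(c_1\alpha,\theta_1) \cdots \wt{U}_d(c_d\alpha,\theta_d)$. Then
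\begin{align*}
 F_a - \wt{F} = \sum_{i} \wt{U}_1 \cdots \wt{U}_{i-1} (U_i - \wt{U}_i) U_{i+1} \cdots U_d.
\end{align*}
We apply~\eqref{eq:prod:ChainOne} to each term at fixed $\alpha$, noting that
$\prod_{j<i} b_j = \delta_{i-1}$ and $\prod_{j>i} b_j^{-1} = \delta_i$.
Since $\alpha \mapsto c_i\alpha$ preserves the measure of $\T$, we obtain
\begin{align*}
 \|F_a - \wt{F}\|_2^2 \lessapprox \sum_i \delta_{i-1} \delta_i N^{-z} \mu_i \lesssim N^{-z}.
\end{align*}

In cases (ii) and (iii) we take $\wt{U}_i = U_i^{\leq \Lambda}$ with
$\Lambda = N^{(\ell + \eps')/d}$.
Proposition~\ref{thm:mat:Eight} gives~\eqref{eq:proof:Approx}, and $F' = \wt{F}$ is suitable.

In case (i) we have $0 \leq z \leq 1$, and we take $\wt{U}_i = U_i^{\leq \Lambda_i}$ with
\begin{align*}
 \Lambda_i = \min\big( 2N/\beta_i ,\ 4\max(\beta_i, N^{z/2}) \big) \leq 4N^{1/2}.
\end{align*}
Then~\eqref{eq:proof:Approx} follows from~\eqref{eq:mat:Trivial} and
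Proposition~\ref{thm:mat:Six}. We again take $F' = \wt{F}$, and we must check that
$\prod_i \Lambda_i \lesssim N^{s + z/2}$.
This is clear if some $\beta_i \leq N^{z/2}$, since $d - 1 = 2s$.
Otherwise $\Lambda_i \lesssim \min(N/\beta_i,\beta_i)$ and $b_i \neq 1$ for all $i$.
Let $\mathcal{J}$ be the smaller of the sets $\{i : b_i > 1\}$ and $\{i : b_i < 1\}$, so
that $|\mathcal{J}| \leq s$. As $\prod_i b_i = 1$,
\begin{align*}
 \prod_i \Lambda_i \lesssim \prod_{i \in \mathcal{J}} \frac{N}{\beta_i}
 \prod_{i \notin \mathcal{J}} \beta_i = N^{|\mathcal{J}|} \leq N^s.
\end{align*}

Case (iv) follows from (ii) if $\ell < d/2 + 10$. Otherwise we apply
Proposition~\ref{thm:mat:Layers} with $M = N^{(\ell - 10)/d}$, which
gives~\eqref{eq:proof:Approx}. We expand $\wt{F}$ into $O((\log N)^d)$ products indexed by
$(\Lambda_1,\dots,\Lambda_d)$, and we let $F'$ be the sum of those with
$\prod_i \Lambda_i \leq N^\ell$. By~\eqref{eq:prod:ChainAll}, each of the others has
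squared $L^2$ norm
$\lessapprox (M^d / N^\ell)^{1/2} = N^{-5} \leq N^{-z}$.
\end{proof}

\textit{Proof of Theorem~\ref{thm:Trunc}.}
Case (ii), used with an arbitrarily small parameter in place of $\eps$, gives
$\int_{E_\lambda} |F_a|^2 \lessapprox \lambda^{-6/d}$ for
$N^{d/4 + \eps} \leq \lambda \lesssim N^{d/2}$. We sum over dyadic~$\lambda$.
\qed

\smallskip

We treat the two remaining theorems together. Let $\kappa = d - k$ in the setting of
Theorem~\ref{thm:Hyper} and $\kappa = d$ in that of Theorem~\ref{thm:Graph}, and define
\begin{align*}
 \sigma = \frac{k}{\kappa - s}, \qquad p_* = 2 + 2\sigma, \qquad \tau = 2^{1-k}.
\end{align*}
In both settings $p_*$ is the critical exponent, and the bound claimed for $p > p_*$ is
$N^{\kappa(p/2 - 1) - k}$. Our assumptions on $d$ imply that $d(1-\tau) < \kappa$.

\begin{proposition}
\label{thm:proof:Low}
There exists $\ell_0$ with $d(1-\tau) < \ell_0 < \kappa$ such that
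\begin{align*}
 |E_\lambda| \lessapprox N^{s\sigma} \lambda^{-p_*}
 \qquad\text{for $0 < \lambda \leq N^{\ell_0/2}$}.
\end{align*}
\end{proposition}

\begin{proof}
For $\lambda \leq N^{s/2 + \eps}$ we use $\lambda^2 |E_\lambda| \leq 1$.
For larger $\lambda$, it suffices to check that Proposition~\ref{thm:proof:Mass} provides an
exponent
\begin{align}
\label{eq:proof:Goal}
 z \geq \sigma(\ell - s)
\end{align}
for all $\ell$ from $s$ to some point beyond $d(1-\tau)$.
When $d$ is odd we have $\sigma \leq 2$, so (i) gives~\eqref{eq:proof:Goal} for
$\ell \leq d/2$. It remains to consider $\ell \geq d/2$.

Let $k = 3$. With the exponent of (ii), the inequality~\eqref{eq:proof:Goal} reads
$\ell(d - \kappa + s) \leq ds$. If $\kappa = d$, it holds for $\ell \leq d$.
If $\kappa = d - 3$, it holds for $\ell \leq ds/(s+3)$, and this exceeds $3d/4$ since
$s \geq 10$.

Let $k = 4$. We use (ii) up to $\ell = 3d/4$ and (iii) afterwards.
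At $\ell = \frac d2, \frac{3d}{4}, \frac{7d}{8}, d$ this gives
$z = \frac32, \frac94, \frac{25}{8}, 4$, and $z$ is affine between these points.
At the first point~\eqref{eq:proof:Goal} holds, and at the second it reads
$7s \geq 12d - 9\kappa$. If $\kappa = d$, this is true for $d \notin \{1,3,5\}$, and there is
equality in~\eqref{eq:proof:Goal} at $\ell = d$.
If $\kappa = d - 4$ and $d \geq 208$, then $7s > 3d + 100$. This
gives~\eqref{eq:proof:Goal} at the second point, and with strict inequality at the third.

Let $k = 5$, and write $\ell = d\psi$ with $\frac12 \leq \psi \leq 1$.
Since $\sigma \leq 10/(d-10)$ and $s \geq (d-1)/2$, we have
$\sigma(\ell - s) \leq 10\psi - 5 + \frac{55}{d-10}$, while (iv) gives
$z = 9\psi - 4 - \frac{90}{d}$. Thus~\eqref{eq:proof:Goal} holds for
$\psi \leq 1 - \frac{145}{d-10}$, and this exceeds $\frac{15}{16}$ when $d \geq 2400$.
\end{proof}

The highest levels are handled by the Tomas--Stein argument, in the discrete form due to
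Bourgain~\cite{Bourgain:Sphere,Bourgain:Lattice}.

\begin{proposition}
\label{thm:proof:High}
We have $\|F_a\|_\infty \lesssim N^{\kappa/2}$ and, for every $q > p_*$,
\begin{align*}
 |E_\lambda| \lesssim N^{\kappa(q/2 - 1) - k} \lambda^{-q}
 \qquad\text{for $\lambda \geq N^{\ell_0/2}$}.
\end{align*}
\end{proposition}

\begin{proof}
Let $S$ and $S^*$ be as in Appendix~\ref{sec:weyl}, and let
\begin{align*}
 K(\alpha,\bftheta) = \prod_i S(c_i\alpha,\theta_i),
 \qquad
 \Theta(\alpha) = \max_i S^*(c_i\alpha),
 \qquad
 \mathcal{A} = \{ \Theta^d > \lambda^2/2 \},
\end{align*}
so that $|K| \leq \Theta^d$. Since $\ell_0 > d(1-\tau)$,
Proposition~\ref{thm:weyl} gives
\begin{align}
\label{eq:proof:Arcs}
 \int_{\mathcal{A}} \Theta^r \dd\alpha \lesssim N^{r-k} \qquad (r > 3k/2).
\end{align}

Suppose that $\kappa = d$. The uniform bound is Cauchy--Schwarz.
Define $r$ by $q = 2 + 2r/d$, so that $r > kd/(d-s) \geq 3k/2$.
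Let $g = 1_{E_\lambda} F_a/|F_a|$. The Fourier coefficients of $K$ are non-negative and equal
to $1$ on $\Gamma$, whence
\begin{align*}
 \lambda^2 |E_\lambda|^2 \leq |\langle F_a,g \rangle|^2 \leq \langle K \ast g, g \rangle.
\end{align*}
The Fourier coefficients of $K 1_{\mathcal{A}}(\alpha)$ are at most $|\mathcal{A}|$ in modulus,
and $|K| \leq \lambda^2/2$ for $\alpha \notin \mathcal{A}$. The right-hand side is thus at most
$|\mathcal{A}||E_\lambda| + \frac12 \lambda^2 |E_\lambda|^2$. By~\eqref{eq:proof:Arcs},
$\lambda^2 |E_\lambda| \leq 2|\mathcal{A}| \lesssim N^{r-k} \lambda^{-2r/d}$, as required.

Suppose that $\kappa = d - k$. By~\eqref{eq:proof:Arcs} with $r = d$ and
$\lambda = N^{\ell_0/2}$, we have $|Z_m| \leq \int \Theta^d \lesssim N^{d-k}$, which gives the
uniform bound. Define now $r$ by $q = 2d/(d-r)$, so that $3k/2 \leq kd/(d-s) < r < d$.
We view $E_\lambda$ as a subset of $\T^d$, and define $g$ as above from $F_a(0,\cdot)$.
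The same argument, with the kernel $\int K(\alpha,\cdot) e(-m\alpha) \dd\alpha$, gives
\begin{align*}
 \lambda^2 |E_\lambda|^2
 \leq \int_\T |\langle K(\alpha,\cdot) \ast g, g \rangle| \dd\alpha
 \leq |E_\lambda| \int_\T \min( 1, |E_\lambda| \Theta^d ) \dd\alpha.
\end{align*}
The complement of $\mathcal{A}$ contributes at most half of the left-hand side.
On $\mathcal{A}$ we use $\min(1,x) \leq x^{r/d}$ and~\eqref{eq:proof:Arcs}.
This yields $\lambda^2 |E_\lambda| \lesssim N^{r-k} |E_\lambda|^{r/d}$, which rearranges to the
stated bound.
\end{proof}

\textit{Proof of Theorems~\ref{thm:Hyper} and~\ref{thm:Graph}.}
Let $p > p_*$ and choose $q \in (p_*,p)$.
We insert Propositions~\ref{thm:proof:Low} and~\ref{thm:proof:High} in
$\|F_a\|_p^p = p \int \lambda^{p-1} |E_\lambda| \dd\lambda$.
Since $s\sigma = \kappa(p_*/2 - 1) - k$, we obtain
\begin{align*}
 \|F_a\|_p^p
 \lesssim N^{\kappa(p/2 - 1) - k} \big( N^{\eps - (\kappa - \ell_0)(p - p_*)/2} + 1 \big)
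 \lesssim N^{\kappa(p/2-1) - k}
\end{align*}
for $\eps$ small enough. Letting $p$ approach $p_*$ and using H\"older's inequality, we deduce
that $\|F_a\|_{p_*}^{p_*} \lessapprox N^{s(p_*/2 - 1)}$.
Interpolation with $\|F_a\|_2 = 1$ gives the range $2 \leq p \leq p_*$.
\qed

\appendix

\section{Large values of Weyl sums}
\label{sec:weyl}

We record here the consequence of the classical circle method used above.
Fix a smooth function $\eta : \R \rightarrow [0,1]$, equal to $1$ on $[-1,1]$ and supported on
$[-2,2]$. Let
\begin{align*}
 S(\alpha,\theta) = \sum_{n \in \Z} \eta(n/N) e(\alpha n^k + \theta n),
 \qquad
 S^*(\alpha) = \sup_\theta |S(\alpha,\theta)|.
\end{align*}

\begin{proposition}
\label{thm:weyl}
Let $k \geq 3$, $0 < \tau' < \tau = 2^{1-k}$ and $r > 3k/2$. Then
\begin{align*}
 \int_{S^* > N^{1-\tau'}} S^*(\alpha)^r \dd\alpha \lesssim N^{r-k}.
\end{align*}
\end{proposition}

\begin{proof}
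Choose $\zeta > 0$ with $(1-\zeta)\tau > \tau'$, and suppose that $S^*(\alpha) > N^{1-\tau'}$.
By Dirichlet's theorem, $\alpha = u/q + \xi$ with $(u,q) = 1$, $q \leq N^{k-1+\zeta}$ and
$|\xi| \leq N^{1-k-\zeta}/q$. Weyl's inequality~\cite[Lemma~2.4]{Vaughan} and partial
summation give $S^*(\alpha) \lessapprox N (q^{-1} + N^{-1} + qN^{-k})^\tau$, so that
$q \leq N^{1-\zeta}$. By Poisson summation,
\begin{align*}
 S(\alpha,\theta) = \frac{N}{q} \sum_{v \in \Z} S_q(u,v)
 \int_\R \eta(y) e\big( \xi N^k y^k + N(\theta - \tfrac{v}{q}) y \big) \dd y,
\end{align*}
where $S_q(u,v) = \sum_{x \bmod q} e((ux^k + vx)/q)$.
For all but at most one $v$ we have $N|\theta - v/q| \geq N/(2q)$, which exceeds both $1$ and
$|\xi| N^k$ by a factor at least $N^\zeta/2$. By repeated integration by parts, these terms
contribute $O(1)$ in total. The remaining integral is $O((1 + N^k|\xi|)^{-1/k})$, by van der
Corput's lemma.

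Write $q = q_1 q_2$, where $q_1$ is the product of the primes dividing $q$ exactly once.
The sum $S_q$ factors by the Chinese remainder theorem.
At a prime $\varpi \mid q_1$, Weil's bound~\cite[Chapter~11]{IK} gives a factor at most
$k\varpi^{1/2}$, and Hua's bound~\cite[Theorem~7.1]{Vaughan} gives a factor
$O(q_2^{1 - 1/k + \eps})$ modulo $q_2$. Therefore
\begin{align*}
 S^*(\alpha) \lesssim N q^\eps q_1^{-1/2} q_2^{-1/k} (1 + N^k|\xi|)^{-1/k}.
\end{align*}
Integrating in $\xi$ and summing over $u$ and $q$, we bound the integral in the statement by
\begin{align*}
 O\Big( N^{r-k} \sum_{q_1 \geq 1} q_1^{1 - r/2 + \eps}
 \sum_{q_2 \text{ squarefull}} q_2^{1 - r/k + \eps} \Big).
\end{align*}
The first series converges because $r > 4$. The second converges because $r/k - 1 > 1/2$ and
there are $O(x^{1/2})$ squarefull numbers up to $x$.
\end{proof}

\section{Lower bounds}
\label{sec:lower}

Let $R = \sum_i (-1)^{i-1} n_i^k$ and $m = 0$.
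Let $a$ be the indicator function of the points $\bfn \in \Z^d \cap [-N,N]^d$ with
$n_{2i-1} = n_{2i}$ for $i \leq s$, and with $n_d = 0$ if $d$ is odd. These points lie in $Z_0$.
We have $\|a\|_2^2 \asymp N^s$, and $|F_a| \gtrsim N^s$ whenever each
$\theta_{2i-1} + \theta_{2i}$ is within $1/(10N)$ of an integer.
Hence $\|F_a\|_p^p \gtrsim N^{sp/2 - s} \|a\|_2^p$. This matches the first bound in
Theorems~\ref{thm:Hyper} and~\ref{thm:Graph}. For even $d$, it also shows that the exponent
$d/4$ in Theorem~\ref{thm:Trunc} is optimal.

Next let $a$ be the indicator function of any set $A \subset \Z^d \cap [-N,N]^d$.
Then $|F_a| \gtrsim |A|$ when $|\alpha| \leq cN^{-k}$ and $|\theta_i| \leq c/N$ for all $i$,
with $c$ small, and the condition on $\alpha$ is unnecessary if $A \subset Z_0$.
Taking for $A$ the whole box matches the second bound of Theorem~\ref{thm:Graph}.
Taking $A = Z_0$ matches that of Theorem~\ref{thm:Hyper}. Indeed
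$|Z_0| \asymp N^{d-k}$ by the classical asymptotic formula for an indefinite diagonal form in
$d > \max(2^k,k^2)$ variables~\cite[Chapter~8]{Davenport}.

\end{document}
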